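# Coverings of three-manifolds, determinant class and glueing

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to finite covers, the closed 3-manifolds all of whose regular coverings have rational $L^2$-Betti numbers and positive Novikov–Shubin invariants. Every other closed 3-manifold, in particular every hyperbolic one, is universal: its finite covers reproduce the behavior near zero of an arbitrary matrix over an arbitrary rational group ring. Thus Atiyah's rationality question and the Lott–Lück positivity conjecture have negative answers in dimension three, the lowest possible, and the determinant class conjecture reduces to this dimension. As an application we show that determinant class is not preserved under glueing.

**Contents**

0. Introduction
1. Homological algebra over a ring of affiliated operators
2. Universal manifolds
3. Graph manifolds
4. Applications to coverings and glueing

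Appendix: A monotone family of solvable groups

## 0. Introduction

The $L^2$-torsions of a covering, and the comparison and glueing formulas of Burghelea, Friedlander and Kappeler [BFK], require control of the spectrum near zero. In this paper we study how much control is available for the coverings of a given 3-manifold when the deck group is arbitrary.

We first fix some notation. Let $\mathcal A$ be a finite von Neumann algebra and $f$ a morphism of $\mathcal A$-Hilbert modules of finite type. Let $N_f(\lambda)$ be the dimension of the spectral subspace of $|f|$ for $(0,\lambda]$, and put
$$\alpha(f)=\liminf_{\lambda\to0}\frac{\log N_f(\lambda)}{\log\lambda}\in[0,\infty].$$
The morphism $f$ is of *determinant class* if $\int_0^1N_f(\lambda)\,d\lambda/\lambda<\infty$. This holds whenever $\alpha(f)>0$.

A flat bundle of $\mathcal A$-Hilbert modules of finite type, with parallel inner product, over a finite complex $X$ gives a cellular complex with differentials $\partial_q$. It has $L^2$-Betti numbers $b_q$ and Novikov–Shubin invariants $\alpha_q=\alpha(\partial_q)$. Near zero and up to a dilation of $\lambda$, the functions $N_{\partial_q}$ are homotopy invariants [GS]. A homomorphism $\theta:\pi_1X\to\Gamma$ gives a bundle $\mathcal F_\theta$ with fiber $\ell^2\Gamma$. Its invariants are those of the regular covering with deck group $\theta(\pi_1X)$.

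Atiyah [At] asked whether the $b_q$ of a covering can be irrational, and Lott and Lück [LL] conjectured that the $\alpha_q$ are positive. For universal coverings of closed 3-manifolds, rationality and positivity follow from [LL] and geometrization. In general both fail ([Au], [G1], [PSZ], [G2]), with manifold examples obtained by thickening complexes into high dimensions.

The *determinant class conjecture* says that every matrix over every integral group ring is of determinant class. It holds for sofic groups [ES]. The stronger inequality $\det\ge1$ is false [OA], and so is the version with complex coefficients [WWY].

From now on 3-manifolds are closed, connected and oriented, unless they are pieces of a decomposition.

**Definition.** A *simple graph manifold* is a union of at least two pieces $M_v=S_v\times S^1$, with $S_v$ a compact orientable surface of positive genus, glued along tori $T_e$. We require that each $T_e$ joins two different pieces $M_v,M_w$, and that their fibers $f_v,f_w$ have intersection number $b_e\ne0$ on $T_e\subset\partial M_v$.

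The number $b_e$ is symmetric in $v,w$. The *charge* $k_v\in\mathbb Q$ is defined by
$$\sum_{e=(v,w)}f_w/b_e=k_vf_v\quad\text{in }H_1(M_v;\mathbb Q).\tag{0.1}$$
Let $H_M$ be the symmetric matrix with diagonal entries $|k_v|$ whose $(v,w)$ entry, for $v\neq w$, is $-\sum_{e=(v,w)}1/|b_e|$ if $k_vk_w>0$ and zero otherwise. We call $M$ *definite* in either of two cases:

- $H_M$ is positive definite;
- $H_M$ is positive semidefinite and all charges are nonzero and of the same sign.

A 3-manifold is of *type II* if one of its prime summands has positive simplicial volume or is finitely covered by a simple graph manifold which is not definite. Otherwise it is of *type I*.

**Theorem 4.1.** *If $M$ is of type I, it has a finite cover $M_0$ such that every regular covering of every finite cover of $M_0$ has rational $L^2$-Betti numbers and positive Novikov–Shubin invariants. In particular these coverings are of determinant class.*

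**Theorem 4.2.** *If $M$ is of type II, it is universal in the sense of section 2. Moreover:*

*(i) some finite cover of $M$ has regular coverings, with virtually solvable deck groups, on which $b_1$ takes continuum many values;*

*(ii) some finite cover of $M$ has a regular covering with $\alpha_2=0$.*

Neither (i) nor (ii) can occur in dimension at most two, by Lemma 1.1, duality and the Euler–Poincaré formula. All hyperbolic manifolds are of type II. So is every nonpositively curved 3-manifold which does not admit a flat or an $\mathbb H^2\times\mathbb R$ structure (see the end of section 3).

Next we turn to glueing. Theorem 3.2(i) of [BFK], in its arXiv version, asserts that glueing two systems of determinant class gives a system of determinant class. This is not so.

**Theorem 4.3.** *Let $M$ be of type II and $\mathcal A=L^\infty[0,1]$. There is a flat bundle of $\mathcal A$-Hilbert modules of finite type on $M$ which is not of determinant class, although for every Heegaard splitting $M=M_1\cup_\Sigma M_2$ all differentials of $M_i$, $(M_i,\Sigma)$ and $\Sigma$ have closed range.*

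For bundles which come from coverings, the glueing assertion is as strong as the whole conjecture.

**Theorem 4.4.** *Fix one manifold $M$ of type II. The following are equivalent:*

*(a) the determinant class conjecture holds for all groups;*

*(b) every regular covering of every finite cover of $M$ is of determinant class;*

*(c) determinant class is preserved under glueing, for the bundles $\mathcal F_\theta$ on finite covers of $M$.*

**Remark.** We do not decide (a). We also do not know whether the passage to a finite cover in Theorem 4.2 can be avoided.

Several ingredients come from earlier work. For positive simplicial volume the geometric input is the virtual domination theorem of Sun and Liu–Sun ([S1], [LS], [S2]), which we combine with the classical realization of hermitian forms by handles (cf. [Wa]). The matrix $H_M$ comes from the study of surfaces in graph manifolds ([Ne], [BS]). Obtaining irrational numbers from an uncountable family of groups is Austin's idea [Au].

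Section 1 gives an algebraic criterion for rationality and positivity which behaves well under glueing. Section 2 introduces universality and proves it for positive simplicial volume. Section 3 treats graph manifolds, and the four theorems are proven in section 4. The appendix constructs the groups needed for Theorem 4.2(i).

## 1. Homological algebra over a ring of affiliated operators

Fix a group $\Gamma$, and let $\mathcal U$ be the ring of operators affiliated with its von Neumann algebra. For $x\in\mathcal U$ put $d_x(t)=\operatorname{tr}1_{(t,\infty)}(|x|)$, and let
$$\mathcal E=\{x\in\mathcal U:\ d_x(t)=O(t^{-p})\text{ as }t\to\infty,\text{ for some }p>0\}.$$
One has $d_{x+y}(s+t)\le d_x(s)+d_y(t)$ and $d_{xy}(st)\le d_x(s)+d_y(t)$ [FK]. So $\mathcal E$ is a ring, and matrices over it satisfy the same growth condition. An injective selfadjoint morphism $f$ with $\alpha(f)>0$ is invertible over $\mathcal E$.

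We use $\mathcal E$ in the way $\mathcal U$ is used in [Lü, Chapter 8]. Modules are left modules, and matrices act on rows from the right. For a finite subgroup $K\subset\Gamma$, let $e_K$ be the average of its elements.

An $\mathcal E$-module $P$ is *tame* if it is finitely generated projective and $\dim(\mathcal U\otimes_{\mathcal E}P)$ is rational. For example, $\mathcal E\otimes_{\mathbb QK}W$ is tame if $K$ is finite and $W$ is finite dimensional. If $0\to P\to P_1\to\dots\to P_k\to0$ is exact and all $P_i$ are tame, then $P$ is tame.

**Lemma 1.1.** *Let $\Gamma$ act, with finite stabilizers and finitely many orbits of vertices and edges, on a graph whose components are infinite. Let $c_e>0$ and $\epsilon_e=\pm1$ be invariant. Then the operator $\Delta$ with quadratic form $\sum_{e=\{u,u'\}}c_e|\xi_u-\epsilon_e\xi_{u'}|^2$ is injective and $N_\Delta(\lambda)=O(\lambda^{1/2})$.*

*Proof.* The heat kernel of $\Delta$ is dominated by the one for $\epsilon\equiv1$. On an infinite connected graph of bounded degree, with weights bounded away from $0$ and $\infty$, the latter is $O(t^{-1/2})$ on the diagonal (cf. [Wo, §14]). Hence $\operatorname{tr}e^{-t\Delta}=O(t^{-1/2})$. $\square$

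Apply this to a Cayley graph. If $g_1,\dots,g_r$ generate an infinite subgroup of $\Gamma$, then $\sum(1-g_i)^*(1-g_i)$ is invertible in $\mathcal E$. If the $g_i$ commute with $e_K$ and $V=\mathcal Ee_K$, it follows that
$$\text{the maps }V^r\to V\text{ and }V\to V^r\text{ given by the }1-g_i^{\pm1}\text{ are split surjective and split injective, respectively.}\tag{1.1}$$

Let $\pi$ be finitely generated and $\theta:\pi\to\Gamma$. By (1.1), $H_0(\pi;\mathcal E)=0$ if $\theta(\pi)$ is infinite. If $\theta(\pi)=K$ is finite, then $H_q(\pi;\mathcal E)=\mathcal E\otimes_{\mathbb QK}H_q(\pi;\mathbb QK)$ is tame for $q=0,1$. In particular $H_0(\pi;\mathcal E)$ is always tame. Further,
$$H_*(\pi;\mathcal E)=0\quad\text{if a central element }f\in\pi\text{ has image of infinite order,}\tag{1.2}$$
because $1-\theta(f)$ is invertible and induces zero in homology.

Call $\pi$ *tame* if $H_1(\pi;\mathcal E)$ is tame for every $\Gamma$ and every $\theta$.

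**Lemma 1.2.** *If $M$ is a 3-manifold with tame fundamental group, then all its regular coverings have rational $b_q$ and positive $\alpha_q$.*

*Proof.* We may assume that the deck group is infinite. Over $\mathcal E$ the map $\partial_1$ is onto, so $\operatorname{coker}\partial_2\cong H_1\oplus C_0$ is projective. The image of $\partial_2$ is therefore a projective direct summand, and there is a matrix $g$ over $\mathcal E$ with $\partial_2g\partial_2=\partial_2$.

Multiplying $g$ on both sides by the support projections of $\partial_2$ gives the partial inverse of $\partial_2$. This inverse thus has entries in $\mathcal E$, which means $\alpha_2>0$. Lemma 1.1 and Poincaré duality give $\alpha_1=\alpha_3>0$. Finally $b_0=b_3=0$, and $b_2=b_1$ is the dimension of $H_1(M;\mathcal E)$. $\square$

**Lemma 1.3.** *Let $\pi$ be the fundamental group of a finite graph of finitely generated groups $\pi_v,\pi_e$. Then $H_1(\pi;\mathcal E)$ is the direct sum of a tame module and*
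$$Q=\operatorname{coker}\Big(\bigoplus_eH_1(\pi_e;\mathcal E)\to\bigoplus_vH_1(\pi_v;\mathcal E)\Big).$$
*In particular finitely generated free groups, and finite free products of tame groups, are tame.*

*Proof.* In the Mayer–Vietoris sequence
$$0\to Q\to H_1(\pi)\to\bigoplus H_0(\pi_e)\to\bigoplus H_0(\pi_v)\to H_0(\pi)\to0$$
the last three terms are tame. Hence $H_1(\pi)/Q$ is tame, and it splits off. $\square$

**Proposition 1.4.** *The fundamental groups of torus bundles over $S^1$, and of oriented circle bundles over closed orientable surfaces $\Sigma$ of positive genus, are tame.*

*Proof.* We may assume that $\theta(\pi)$ is infinite.

For a torus bundle we show that $Q=0$ in Lemma 1.3. If the torus has infinite image, this follows from (1.2). If it has finite image $K$, the stable letter maps to an element $t$ of infinite order commuting with $e_K$. Then $Q$ is the cokernel of $1-t\Phi$ on $(\mathcal Ee_K)^2$, where $\Phi\in GL_2(\mathbb Z)$. The determinant of $1-t\Phi$ is a nonzero polynomial in $t$, hence invertible in $\mathcal E$.

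For a circle bundle, (1.2) allows us to assume that the fiber has finite image $K$. Put $V=\mathcal Ee_K$. By (1.1), $H_0(\Sigma;V)=0$, so the Gysin sequence gives $H_1(\pi;\mathcal E)=H_1(\Sigma;V)$. By Poincaré duality and the split injectivity in (1.1), $C_*(\Sigma;V)$ is homotopy equivalent to a complex $P_1\to P_0$ of tame modules. Its differential is onto, so its kernel is tame. $\square$

## 2. Universal manifolds

### 2.1. Alexander modules

For $\varphi:\pi_1M\to G$ put
$$L(M,\varphi)=\operatorname{coker}\big(\partial_2:C_2(M;\mathbb QG)\to C_1(M;\mathbb QG)\big).$$
Up to finitely generated free summands, this module depends only on the chain homotopy type. A *stable summand* of a module $L$ is a direct summand of the sum of $L$ and a finitely generated free module. For a matrix $A$ over a group ring, $|A|_1$ denotes the sum of the absolute values of all its coefficients.

**Definition.** $M$ is *universal* if, for every finitely generated free group $F$ and every selfadjoint matrix $A$ over $\mathbb QF$, there are

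- a finite cover $M'$ of $M$ and a finite group $H$,
- a homomorphism $\varphi:\pi_1M'\to F\times H$ whose image has finite index,
- a nonzero polynomial $p\in\mathbb Q[t]$ whose zero set in $[-|A|_1,|A|_1]$ is $\{0\}$,

such that $\operatorname{coker}p(A)$ is a stable summand of the $\mathbb QF$-module $L(M',\varphi)$.

Given these data, a unitary representation $\rho$ of $F$ on an $\mathcal A$-Hilbert module $\mathcal W$ of finite type defines a flat bundle on $M'$ with fiber $\mathcal W\otimes\ell^2H$. For this bundle there is $c>0$ with
$$N_{\partial_2}(\lambda)\ge N_{\rho(A)}(c\lambda)\qquad\text{for small }\lambda.\tag{2.1}$$

Indeed, by Fitting's lemma two presentation matrices of stably isomorphic modules differ by identity blocks, zero rows and invertible factors. Near zero these operations change $N$ by at most a dilation, and $N$ is additive on direct sums. Finally $0<|p(t)|\le C|t|$ for nonzero $t$ in the spectrum of $\rho(A)$.

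**Lemma 2.1.** *Let $f:M\to N$ have nonzero degree and let $\varphi:\pi_1N\to G$. Then $L(N,\varphi)$ is a stable summand of $L(M,\varphi f_*)$. If $N$ is universal, so is $M$.*

*Proof.* Poincaré duality gives a chain map $f^!:C_*(N;\mathbb QG)\to C_*(M;\mathbb QG)$ with $f_*f^!\simeq\deg f$. So $C_*(M)\simeq C_*(N)\oplus\operatorname{cone}(f^!)$, which proves the first claim. For the second, pull the finite covers of $N$ back to $M$, and use that a map of nonzero degree has image of finite index on $\pi_1$. $\square$

### 2.2. Manifolds with positive simplicial volume

**Proposition 2.2.** *For $A\in M_n(\mathbb ZF)$ there are a 3-manifold $N$ and an epimorphism $\varphi:\pi_1N\to F$ such that $L(N,\varphi)$ is stably isomorphic to $\operatorname{coker}A\oplus\operatorname{coker}A^*$.*

*Proof.* Let $W_0$ be a boundary connected sum of copies of $S^1\times D^3$ with fundamental group $F$. In a ball in $\partial W_0$ take a zero-framed unlink $K_1,\dots,K_n,K_1',\dots,K_n'$.

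Write each entry $A_{ij}$ as a sum of terms $\pm g$. For each term, push a finger of $K_i$ along an arc representing $g$ and through $K_j'$, with the given sign. This is an isotopy of the framed link $\bigcup K_i$, while $\bigcup K_j'$ stays fixed. Attach 2-handles along the resulting link to obtain $W$, and put $N=\partial W$. The map $\pi_1N\to\pi_1W=F$ is onto.

The attaching circles are null-homotopic, so $W\simeq R\vee\bigvee_{2n}S^2$ with $R$ a wedge of circles. The spheres are formed by the cores, the traces of the isotopy and the original spanning discs. Within each of the two families they are disjoint and embedded, with trivial normal bundles. So the equivariant intersection matrix is
$$B=\begin{pmatrix}0&A\\A^*&0\end{pmatrix}.$$

With coefficients in $\mathbb ZF$, the complex $C_*(W)$ is equivalent to the sum of $C_*(R)$ and $\mathbb ZF^{2n}$ in degree 2. By duality, $C_*(W,N)$ is equivalent to the sum of $C^{4-*}(R)$ and $\mathbb ZF^{2n}$ in degree 2. The natural map between them is $B$ in degree 2, and it vanishes in the other degrees, where the source or the target is zero. Since $C_*(N)$ is equivalent to its shifted cone, the claim follows. $\square$

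We use the following theorem of Sun [S2]; for hyperbolic $M$ see [S1], [LS].

*If the 3-manifold $M$ has positive simplicial volume and $N$ is any 3-manifold, then some finite cover of $M$ admits a map of degree one to $N$.*

Clear the denominators of $A$ and combine this theorem with Proposition 2.2 and Lemma 2.1, taking $p(t)=t$ and $H=1$. We obtain:

**Corollary 2.3.** *A 3-manifold with positive simplicial volume is universal.*

## 3. Graph manifolds

In this section $M$ is a simple graph manifold.

### 3.1. The plumbing operator of a covering

The image of $H_1(\partial M_v;\mathbb Q)$ in $H_1(M_v;\mathbb Q)$ is spanned by $f_v$ and one class $f_w$ for each boundary torus. Its dimension is the number of boundary tori, so (0.1) is the only relation among these classes.

Consider a covering of $M$, and a compact lift $u$ of $M_v$, of degree $D_u$. Let $\psi_u$ be the rational multiple of its fiber class which projects to $f_v$. For a boundary torus $\hat e$ of $u$, lying over $e=(v,w)$ with degree $m_{\hat e}$, let $\psi_{u,\hat e}\in H_1(\hat e;\mathbb Q)$ be the class which projects to $f_w$. The transfer of (0.1) is
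$$D_uk_v\psi_u=\sum_{\hat e\subset\partial u}\frac{m_{\hat e}}{b_e}\,\psi_{u,\hat e}.\tag{3.1}$$
Since $u$ is again a product, this is the only relation among these classes.

Define a symmetric matrix $\widehat H$, indexed by the compact lifted pieces, by
$$\widehat H_{uu}=D_uk_v,\qquad\widehat H_{uu'}=-\sum_{\hat e=(u,u')}m_{\hat e}/b_e .$$

Suppose that all charges are nonzero, and let $s$ be the diagonal matrix of their signs. For a square summable vector $\xi$ define $r_v\ge0$ by $r_v^2=\sum_{u\text{ over }v}D_u|\xi_u|^2$. In $\operatorname{Re}\langle s\widehat H\xi,\xi\rangle$ the terms from edges joining charges of opposite sign cancel. The degrees of the tori of $u$ over a fixed $e$ add up to $D_u$, so Cauchy–Schwarz gives
$$\sum_{\hat e\text{ over }e}m_{\hat e}|\xi_u||\xi_{u'}|\le r_vr_w .$$
Therefore
$$\operatorname{Re}\langle s\widehat H\xi,\xi\rangle\ \ge\ \sum_uD_u|k_v||\xi_u|^2-2\!\!\sum_{\hat e:\ k_vk_w>0}\!\frac{m_{\hat e}}{|b_e|}|\xi_u||\xi_{u'}|\ \ge\ \langle H_Mr,r\rangle.\tag{3.2}$$

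**Lemma 3.1.** *A finite cover $M'$ of a definite manifold $M$ is definite.*

*Proof.* The manifold $M'$ is simple. If the fiber of $u$ is $d_u\psi_u$, then $b_{\hat e}=d_ud_{u'}b_e/m_{\hat e}$, and (3.1) gives $k_u=D_uk_v/d_u^2$. So the signs of the charges are preserved. After rescaling the coordinates by the $d_u$, the quadratic form of $H_{M'}$ is bounded below by the middle term of (3.2). $\square$

### 3.2. The definite case

**Proposition 3.2.** *If $M$ is definite, then $\pi_1M$ is tame.*

*Proof.* Let $\theta:\pi_1M\to\Gamma$ have infinite image. Call a piece or a torus *finite* or *infinite* according to its image. By Lemma 1.3 it suffices to show that $Q$ is tame.

By (1.2), infinite tori do not contribute. For a finite torus $e=(v,w)$ with image $K$,
$$H_1(T_e;\mathcal E)=\mathcal Ee_K\otimes H_1(T_e;\mathbb Q)=X_{e,v}\oplus X_{e,w},$$
where $X_{e,v}$ and $X_{e,w}$ correspond to $f_v$ and $f_w$.

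**(I) Infinite pieces.** Let $M_v$ be infinite. We claim that each $X_{e,v}$ maps to zero in $H_1(M_v;\mathcal E)$, and that
$$\bigoplus_{e=(v,w)\text{ finite}}X_{e,w}\to H_1(M_v;\mathcal E)$$
is split injective with tame cokernel.

If $\theta(f_v)$ has infinite order, all these modules vanish. Otherwise let $V=\mathcal Ee_{\langle\theta(f_v)\rangle}$. By (1.1), $H_0(S_v;V)=0$. The Künneth formula then gives $H_1(M_v;\mathcal E)=H_1(S_v;V)$ and shows that the $X_{e,v}$ map to zero. Since $b_e\ne0$, it also identifies the displayed map with $H_1(\partial S_v;V)\to H_1(S_v;V)$.

By duality and (1.1), $H_2(S_v,\partial S_v;V)=0$ and $H_1(S_v,\partial S_v;V)$ is tame. So is $H_0(\partial S_v;V)$. The claim now follows from the exact sequence
$$0\to H_1(\partial S_v)\to H_1(S_v)\to H_1(S_v,\partial S_v)\to H_0(\partial S_v)\to0 .$$

**(II) Reduction to $\widehat H$.** By (I), the relations $X_{e,w}$ with $e=(v,w)$ and $M_v$ infinite merely eliminate a direct summand of $H_1(M_v;\mathcal E)$, and they leave a tame complement.

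The remaining relations are the $X_{e,w}$ with $M_v$ finite. Such a relation kills the class $f_w$ in $H_1(M_v;\mathcal E)$ if $M_w$ is infinite. It identifies this class with the fiber class of $M_w$ if $M_w$ is finite.

For finite $M_v$, the module $H_1(M_v;\mathcal E)$ is obtained by applying $\mathcal E\otimes_{\mathbb Q\Gamma}-$ to the rational homology of the lifts of $M_v$ to the principal $\Gamma$-covering. These lifts are compact. In the homology of a lift $u$, the span of the classes in (3.1) has a complement invariant under the finite stabilizer of $u$. These complements give a tame summand which the relations do not meet. Hence $Q$ is the sum of a tame module and the cokernel of $\widehat H$ over $\mathcal E$.

**(III) $\widehat H$ is invertible over $\mathcal E$.** If $H_M$ is positive definite, (3.2) shows that the selfadjoint operator $\widehat H$ is bounded below, hence invertible.

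Otherwise all charges have the same sign $s$, and $H_M$ is irreducible, semidefinite and singular. By Perron–Frobenius its kernel is spanned by a positive vector $a$, and its proper principal submatrices are positive definite. So if some piece is infinite, (3.2) again shows that $\widehat H$ is bounded below.

If all pieces are finite, then $H_Ma=0$ gives
$$s\langle\widehat H\xi,\xi\rangle=\sum_{\hat e=(u,u')}\frac{m_{\hat e}a_va_w}{|b_e|}\left|\frac{\xi_u}{a_v}-s\operatorname{sgn}(b_e)\frac{\xi_{u'}}{a_w}\right|^2 .$$
The components of the dual graph of the covering are infinite, so Lemma 1.1 applies. $\square$

### 3.3. The remaining case

Let $\mathcal P$ be the convex hull of the signed permutation matrices of size 4. It is a rational polytope with $0$ in its interior. It contains $\pm J/4$, where $J$ is the matrix all of whose entries are 1.

Suppose that matrices $h_e\in\mathcal P$ are assigned to the oriented edges, with $h_{\bar e}=h_e^T$, and that an edge $e_0$ is chosen. Form the symmetric block matrix with diagonal blocks $k_vI$ and off-diagonal blocks $-\sum_{e=(v,w)}h_e/b_e$. Let $B(t)$ be the result of adding $tI$ to $h_{e_0}$ and $h_{\bar e_0}$ in this matrix.

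**Lemma 3.3.** *If $M$ is not definite, one can choose rational $h_e$, with $h_{e_0}$ in the interior of $\mathcal P$, so that the rank of $B(0)$ is smaller than the rank of $B(t)$ over $\mathbb Q(t)$.*

*Proof.* All $h_e$ not specified below are zero. When all charges are nonzero, a *sign component* means a component of the subgraph formed by the edges with $k_vk_w>0$. The matrix $H_M$ is the direct sum of its restrictions $H_U$ to the sign components $U$. There are three cases.

**(A) Some $k_v$ is zero.** Take any $e_0=(v,w)$. The block of $B(t)$ on $\{v,w\}$ is singular exactly for $t=0$, and the rest of $B(t)$ is constant.

**(B) All charges are nonzero and $H_M$ is semidefinite.** Then both signs occur, and some $H_U$ is singular. Let $s$ be the sign on $U$, and put $h_e=s\operatorname{sgn}(b_e)I$ on the edges of $U$. Choose $e_0=(v,w)$ with $v\in U$ and $w\notin U$, so that $k_w$ has sign $-s$.

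In the block of $B(t)$ on $U\cup\{w\}$, the Schur complement of $k_wI$ is
$$s\Big(H_U+\frac{t^2}{b_{e_0}^2|k_w|}E_{vv}\Big)\otimes I,$$
where $E_{vv}$ is a matrix unit. The kernel of $H_U$ is spanned by a positive vector. So this complement is singular for $t=0$ and for no other real $t$.

**(C) All charges are nonzero and some $H_U$ has a negative eigenvalue.** Let $s$ be the sign on $U$. By Perron–Frobenius there are $0<\tau<1$ and $a_v>0$, for $v\in U$, with
$$|k_v|a_v=\tau\sum_{e=(v,w)\text{ in }U}a_w/|b_e| .$$
With $x_e=\tau a_va_w/|b_e|$ this reads
$$|k_v|a_v^2=\sum_{e=(v,w)\text{ in }U}x_e .\tag{3.3}$$

Replace the $x_e$ by nearby rational numbers and redefine the $a_v$ by (3.3). Then $a_v^2$ is rational. By the four squares theorem the sphere of radius $a_v$ in $\mathbb R^4$ has a rational point, hence a dense set of them. Choose a rational column $\xi_v$ on this sphere close to $\frac{a_v}2(1,1,1,1)^T$. For $e=(v,w)$ in $U$ put
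$$h_e=\frac{s\,b_e\,x_e}{a_v^2a_w^2}\,\xi_v\xi_w^T .$$
This matrix is rational. It is close to $\pm\tau J/4$, so it lies in the interior of $\mathcal P$.

By (3.3), the vector $\xi$, extended by zero outside $U$, lies in $\ker B(0)$. Let $e_0=(v,w)$ be any edge of $U$. Then
$$\langle B'(0)\xi,\xi\rangle=-2\langle\xi_v,\xi_w\rangle/b_{e_0}\ne0 .$$
So the Schur complement of $B(t)$ on $\ker B(0)$ is nonzero to first order in $t$, and the rank increases. $\square$

**Proposition 3.4.** *If $M$ is not definite, it is universal.*

*Proof.* Let $A\in M_n(\mathbb QF)$ be selfadjoint, and take $h_e$ and $e_0$ from Lemma 3.3. The Smith normal form of $B(t)$ over $\mathbb Q[t]$ has a nonzero entry $p_0$ with $p_0(0)=0$. For small rational $\varepsilon>0$, the polynomial $p(t)=p_0(\varepsilon t)$ has no other zero in $[-|A|_1,|A|_1]$. Substituting $\varepsilon A$ for $t$ shows that $\operatorname{coker}p(A)$ is a direct summand of $\operatorname{coker}B(\varepsilon A)$. It remains to realize the latter module.

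*Labels.* Let $H$ be the group of signed permutation matrices of size $4n$, and map $F\times H$ to $M_{4n}(\mathbb QF)$ by $(g,\sigma)\mapsto g\sigma$. Put
$$\tilde h_e=h_e\otimes I_n\quad(e\ne e_0,\bar e_0),\qquad\tilde h_{e_0}=h_{e_0}\otimes I_n+\varepsilon I_4\otimes A,\qquad \tilde h_{\bar e_0}=\tilde h_{e_0}^* .$$
Each $\tilde h_e$ is a rational convex combination of elements of $F\times H$. This needs proof only for $e_0$.

Since $h_{e_0}$ is interior, $h_{e_0}\otimes I_n$ is a positive rational combination of elements of $H$ of total weight less than 1. Since $H=-H$ spans the matrix algebra, the same holds for $\tilde h_{e_0}$, with elements of $F\times H$, when $\varepsilon$ is small. Distribute the remaining weight over the cancelling pairs $(g,I),(g,-I)$, where $g$ runs through $1$ and a basis of $F$.

Taking a common denominator $m$, we write each $\tilde h_e$ as the average of a list of $m$ elements of $F\times H$.

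*The cover.* For each $v$ take the $m$-fold cyclic cover of $S_v$ dual to a nonseparating simple closed curve. It is trivial over $\partial S_v$. The corresponding covers of the pieces glue to a cover $M'$ of $M$. Its dual graph $\mathcal G$ has the same vertices, and $m$ parallel edges for each $e$. The intersection numbers are unchanged, and the charges are $mk_v$.

Label the $m$ edges over $e$ by the list for $\tilde h_e$, and the reversed edges by the inverse elements. This defines
$$\varphi:\pi_1M'\to\pi_1\mathcal G\to F\times H .$$
The labels $(g,I)$ over $e_0$ ensure that the image contains $F\times1$.

*The Alexander module.* Embed $\mathcal G$ in $M'$ as a retract. With coefficients in $\mathbb Q[F\times H]$, the module $L(M',\varphi)$ is then stably isomorphic to $H_1(M',\mathcal G)$. By Mayer–Vietoris, this is the cokernel of the map from the first homology of the tori to that of the pieces.

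The coefficients are trivial on each piece. So by (0.1) this cokernel is the sum of a free module and the cokernel of the matrix with diagonal entries $mk_v$ and off-diagonal entries $-\sum(\text{label})/b_e$.

The standard representation $\mathbb Q^{4n}$ of $H$ is irreducible, hence a direct summand of $\mathbb QH$. In this representation the matrix just described becomes $mB(\varepsilon A)$. Thus $\operatorname{coker}B(\varepsilon A)$ is a stable summand of $L(M',\varphi)$ over $\mathbb QF$. $\square$

**Remark.** A nonpositively curved metric on $M$ yields numbers $a_v>0$ and $\gamma_e=\gamma_{\bar e}\in(-1,1)$ with $k_va_v=\sum_{e=(v,w)}\gamma_ea_w/|b_e|$ [BS]. Suppose that $M$ were definite. Multiply these equations by $\operatorname{sgn}(k_v)a_v$ and add them. If some edge joins charges of equal sign, the result is $0>\langle H_Ma,a\rangle$. Otherwise it is $0=\sum|k_v|a_v^2$. Both are impossible, so nonpositively curved simple graph manifolds are of type II.

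## 4. Applications to coverings and glueing

### 4.1. The dichotomy

By geometrization (cf. [AFW]), a prime 3-manifold with zero simplicial volume is finitely covered by one of the following:

- $S^3$ or $S^2\times S^1$;
- a torus bundle over $S^1$;
- an oriented circle bundle over an orientable surface of positive genus;
- a simple graph manifold.

Each of these classes is closed under finite covers.

*Proof of Theorem 4.1.* Let $M_1,\dots,M_k$ be the prime summands of $M$. By Propositions 1.4 and 3.2 and Lemmas 1.3 and 3.1, each $\pi_1M_i$ has a normal subgroup $\pi_i'$ of finite index all of whose finite index subgroups are tame.

Let $M_0$ correspond to the kernel of $\pi_1M\to\prod_i\pi_1M_i/\pi_i'$. By Kurosh's theorem, a finite index subgroup of $\pi_1M_0$ is a finite free product of copies of $\mathbb Z$ and finite index subgroups of the $\pi_i'$. It is tame by Lemma 1.3, and Lemma 1.2 finishes the proof. $\square$

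*Proof of Theorem 4.2.* A manifold with a universal finite cover is universal. So by Corollary 2.3 or Proposition 3.4, some prime summand of $M$ is universal. Since $M$ maps to this summand with degree one, $M$ is universal by Lemma 2.1.

(i) Take $F$, $A$ and the quotients $\Gamma_S$ from the appendix, and let $M',H,\varphi,p$ be given by universality. For a finitely presented $\mathbb QF$-module $L$ put
$$\delta_S(L)=\dim\big(\mathcal U(\Gamma_S)\otimes_{\mathbb QF}L\big).$$
This number is additive on direct sums. By Proposition A it is nondecreasing in $S$ for every $L$. It is strictly increasing for $L=\operatorname{coker}p(A)$, since $p(A)$ and $A$ have the same kernel. Hence $\delta_S(L(M',\varphi))$ is strictly increasing in $S$.

If $M'$ has $c_0$ vertices, the covering defined by $\pi_1M'\to\Gamma_S\times H$ satisfies
$$b_1=\delta_S\big(L(M',\varphi)\big)/|H|-c_0+b_0,\qquad b_0\in\mathbb Q .$$
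There is a chain of subsets $S\subset\mathbb N$ indexed by $\mathbb R$, obtained from Dedekind cuts. Along it $b_1$ takes continuum many values.

(ii) By [G2] there are a group $\Gamma$, which we may take to be finitely generated, and a selfadjoint element $a\in\mathbb Z\Gamma$ with $\alpha(a)=0$. Write $\Gamma$ as a quotient of $F$, lift $a$ to a selfadjoint element of $\mathbb QF$, and apply (2.1). $\square$

Universality passes to finite covers by Lemma 2.1. So the conclusions of Theorems 4.1 and 4.2 exclude each other, and each of them characterizes the corresponding type.

### 4.2. Glueing along a Heegaard surface

Let $M=M_1\cup_\Sigma M_2$ be a Heegaard splitting, and consider a flat bundle on $M$. Each $M_i$ is homotopy equivalent to a graph. The complex of $(M_i,\Sigma)$ is dual to that of $M_i$, and the two differentials of $\Sigma$ are dual to each other. Moreover $\pi_1\Sigma$ and $\pi_1M_i$ surject onto $\pi_1M$.

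Up to dilation, $N_{\partial_1}$ depends only on the holonomy group acting on the fiber, and not on the choice of its generators. It follows that, near zero,
$$\text{every }N_{\partial_q}\text{ of }M_i,\ (M_i,\Sigma)\text{ and }\Sigma\text{ vanishes or is equivalent to }N_{\partial_1}\text{ of }M.\tag{4.1}$$

*Proof of Theorem 4.3.* Let $F=\langle x,y\rangle$ and $A=2-x-x^{-1}$, and take $M',H,\varphi$ from universality. Let $F$ act on $\mathcal W=L^2([0,1],ds)$ by the multiplication operators
$$\rho(x)=\exp\big(ie^{-1/s}\big),\qquad\rho(y)=e^{2\pi i\sqrt2}.$$
Then $0<\rho(A)\le e^{-2/s}$ almost everywhere. So $N_{\rho(A)}(\lambda)\ge2/\log(1/\lambda)$ for small $\lambda$. By (2.1), the associated bundle on $M'$ is not of determinant class.

The image of $\varphi$ has finite index, so it contains some $(y^k,1)$ with $k\ne0$. This element acts by a scalar different from 1. Hence $\partial_1^*$ is bounded below.

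The direct image of this bundle under $M'\to M$ has the same cellular complex. By (4.1) it has the required properties. $\square$

**Remark.** The step in [BFK] which fails is Proposition 1.1(C), used in the proof of Proposition 2.5(2). It says that if $f_1$ and $f_2$ are of determinant class, then so is $(f_1,f_2):\mathcal W\to\mathcal V_1\oplus\mathcal V_2$. On $L^2[0,1]\oplus L^2[0,1]$ the maps $f_1(u,v)=u$ and $f_2(u,v)=u+e^{-1/s}v$ are onto, hence of determinant class. But $(f_1,f_2)$ has a singular value comparable to $e^{-1/s}$.

The appropriate additional hypothesis is that the long cohomology sequence be of determinant class. When the pieces are of determinant class, this is equivalent to the glued manifold being so ([BFK, Theorem 1.14], [Lü, Theorem 3.35]).

*Proof of Theorem 4.4.* The implications (a) $\Rightarrow$ (b) $\Rightarrow$ (c) are immediate.

By Lemma 1.1 and (4.1), the two systems of a Heegaard splitting are of determinant class for every $\mathcal F_\theta$. Hence (c) implies (b).

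Assume (b), and let $D$ be a matrix over $\mathbb Z\Gamma$. We may replace $\Gamma$ by the subgroup generated by the support of $D$, and lift $D$ to a matrix $\widetilde D$ over $\mathbb ZF$ with $F$ finitely generated and free. Apply universality to $A=\widetilde D^*\widetilde D$. The covering defined by $\pi_1M'\to\Gamma\times H$ is of determinant class by (b). By (2.1), $D^*D$ is of determinant class, and hence so is $D$. $\square$

## Appendix: A monotone family of solvable groups

Universality exhibits $\operatorname{coker}p(A)$ only as a summand, and gives no information about the complement. To rule out cancellation we need a family of groups along which *all* kernel dimensions move in the same direction.

Let $\Lambda=\mathbb Z\wr\mathbb Z=\langle t,x\rangle$. Hall [Ha] constructed a central extension $\widetilde\Lambda=\langle t,x\rangle$ of $\Lambda$ whose kernel is free abelian on the elements $z_k=[x,t^kxt^{-k}]$, $k\ge1$. For $S\subset\mathbb N$ put
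$$\Lambda_S=\widetilde\Lambda/\langle z_k:k\in S\rangle,\qquad\Gamma_S=\Big(\bigoplus_\Lambda(\mathbb Z/2)^2\Big)\rtimes\Lambda_S .$$
The group $\Gamma_S$ is solvable. It is a quotient of the free group $F$ on $t,x,a_t,a_x$, where $a_t,a_x$ map to generators of the copy of $(\mathbb Z/2)^2$ at the identity. Let
$$A=\sum_{g\in\{t,x\}}(1-g)^*\Big(1+\tfrac12(a_g+a_g^{-1})\Big)(1-g)\in\mathbb QF .$$

**Proposition A.** *Let $S\subsetneq S'$. For every matrix $D$ over $\mathbb QF$ one has $\operatorname{rank}_{\Gamma_S}D\ge\operatorname{rank}_{\Gamma_{S'}}D$. For $D=A$ the inequality is strict.*

*Proof.* For an amenable group and a Følner sequence $E_i$, the von Neumann rank of a matrix $D$ with $m$ rows is
$$\lim_i\ \dim_{\mathbb C}\big(\mathbb C[E_i]^mD\big)/|E_i|$$
by [El]. The kernel $Z$ of $\Gamma_S\to\Gamma_{S'}$ is central and free abelian. Take a Følner sequence $E_i$ in $\Gamma_{S'}$, and lift it bijectively to sets $\widetilde E_i\subset\Gamma_S$. For sufficiently large boxes $Z_i\subset Z$, the sets $Z_i\widetilde E_i$ form a Følner sequence in $\Gamma_S$.

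Consider the translates of the rows of $D$ by elements of $\widetilde E_i$. They lie in a free module over the domain $\mathbb C[Z]$. If $r$ of them have linearly independent images over $\Gamma_{S'}$, then one of their $r\times r$ minors has nonzero augmentation. So they are independent over $\mathbb C[Z]$, and their $r|Z_i|$ translates by $Z_i$ are independent over $\mathbb C$. This proves the inequality.

For strictness we use the familiar passage from lamplighters to percolation ([DS], [LNW]). The Fourier transform on $\bigoplus_\Lambda(\mathbb Z/2)^2$ gives Bernoulli bond percolation, with parameter $\frac12$, on the Cayley graph of $\Lambda$. It turns $A$ into twice the Laplacian of the pullback of the open subgraph to $\Lambda_S$. The kernel consists of the square summable functions which are constant on clusters. Thus
$$\dim_{\Gamma_S}\ker A=\mathbb E\big[1/|C_S|\big],$$
where $C_S$ is the cluster of the identity in $\Lambda_S$ and $1/\infty=0$. Since $C_S$ covers $C_{S'}$, we always have $|C_S|\ge|C_{S'}|$.

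Choose $k\in S'\setminus S$. The word $[x,t^kxt^{-k}]$ traces a simple loop of length $4k+4$ in $\Lambda$. With positive probability this loop is exactly the cluster of the identity in $\Lambda$. On that event $C_{S'}$ is a finite loop, while $C_S$ is an infinite line. So the expectation for $S'$ is strictly larger. $\square$
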